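\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hd}{\hat d}

\title{The threshold for embedding an arbitrary spanning tree in a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a tree $T$ with $n$ vertices, let $\kappa(T)$ be the least $d$ such that $\sum_{r_i\geq 1}d^{r_i}\geq n\log(n/s)$ whenever $T$ is covered by $s$ balls with radii $r_1,\ldots,r_s$. We show that the threshold for $\GG(n,p)$ to contain $T$ is given by $-n\log(1-p)=\max\{\log n,\kappa(T)\}$. This is correct up to a factor $e+o(1)$ for every tree. It is correct up to a factor $1+o(1)$ for every tree whose maximum degree does not lie between $\log n$ and a constant multiple of $\log n$. As a consequence, the order of the threshold for any spanning tree is an explicit function of its degree sequence.
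\end{abstract}

\section{Introduction}

How dense must the binomial random graph $\GG(n,p)$ be before it contains a prescribed spanning tree $T$? Isolated vertices force $p$ to be at least about $\log n/n$. Kahn conjectured that a constant multiple of this is enough when $T$ has bounded degree (see~\cite{KLW}).

Alon, Krivelevich and Sudakov~\cite{AKS} confirmed this for trees with linearly many leaves. Hefetz, Krivelevich and Szab\'o~\cite{HKS} showed that $p=(1+\e)\log n/n$ suffices for these trees, and for those with a bare path of linear length. Kahn, Lubetzky and Wormald~\cite{KLW} proved the conjecture for combs, and Montgomery~\cite{M14} found the sharp threshold for combs and for other bounded degree trees with many teeth or many long bare paths. Montgomery~\cite{M19} later proved the whole conjecture, embedding all the trees simultaneously. For a single tree it also follows from the theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP}. Recently, Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} made the constant independent of the degree bound. They expect its true value to be $1$.

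Less is known when the maximum degree $\Delta$ grows. Krivelevich~\cite{K10} showed that $np\geq C\max\{\Delta\log n,n^{\e}\}$ is enough. When $\Delta\geq n^\e$ this is tight for certain trees, which have dominating sets smaller than those of the random graph. Tran~\cite{Tran} proved the second Kahn--Kalai conjecture for trees, which locates the threshold of every tree to within a factor $O(\log n)$.

Here we find the threshold of every spanning tree. The obstruction that governs it is a form of domination at all distances. Suppose that $T$ is covered by $s$ balls with integer radii $r_1,\ldots,r_s\geq 0$. In a random graph with average degree $d$, balls with the same positive radii should miss about $n\exp(-\sum_{r_i\geq1}d^{r_i}/n)$ vertices. If the graph is to contain $T$, then this cannot be much more than $s$.

\begin{defn}
For a tree $T$ with $n$ vertices, let $\kappa(T)$ be the least $d\geq 0$ such that
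\begin{equation}\label{cover}
\sum_{i:\,r_i\geq 1}d^{r_i}\geq n\log(n/s)
\end{equation}
for every $s$ and every cover of $V(T)$ by $s$ balls of $T$ with radii $r_1,\ldots,r_s$. Let
\[
p_T=1-\exp\left(-\max\{\log n,\kappa(T)\}/n\right).
\]
\end{defn}

Thus $p_T\sim\max\{\log n,\kappa(T)\}/n$ whenever $\kappa(T)=o(n)$.

\begin{theorem}\label{main}
For each $\e>0$ there is a constant $C$ such that the following holds for any sequence of trees $T=T_n$ with $n$ vertices.
\begin{enumerate}
\item[(i)] If $p\geq(1+\e)p_T$, then $\GG(n,p)$ almost surely contains a copy of $T$.
\item[(ii)] If $p\leq(1-\e)p_T$ and $\Delta(T)\notin(\log n,C\log n)$, then $\GG(n,p)$ almost surely contains no copy of $T$.
\item[(iii)] If $p\leq(1-\e)p_T/e$, then $\GG(n,p)$ almost surely contains no copy of $T$.
\end{enumerate}
\end{theorem}

In the range excluded from (ii), the degrees of the random graph are not all close to their mean, and a few vertices of $T$ might be placed on vertices of unusually large degree. We do not determine the sharp constant for all trees in this range.

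Up to a constant factor, only balls of radius at most $1$ matter.

\begin{theorem}\label{degrees}
Let $T$ be a tree with degrees $d_1\geq\ldots\geq d_n$, and let
\[
\kappa_1(T)=\max_{1\leq s\leq n}\ \frac ns\log\frac{n}{n-\sum_{i\leq s}(d_i-2)}.
\]
Then the threshold for $\GG(n,p)$ to contain $T$ is $\min\{1,(\log n+\kappa_1(T))/n\}$, up to an absolute constant factor. If $\kappa_1(T)=o(\log n)$, then $\log n/n$ is a sharp threshold.
\end{theorem}

We always have $\kappa_1=O(\Delta\log\Delta)$, and $\kappa_1=O(\Delta)$ if a positive proportion of the vertices are not leaves. The last statement of Theorem~\ref{degrees} therefore includes every bounded degree tree and almost every labelled tree. Larger balls do affect the sharp threshold. Take the tree of depth $4$ in which the vertices at depths $0$, $1$ and $2$ have $D$ children and those at depth $3$ have $\lfloor D/\log D\rfloor$ children. Here $\kappa_1\sim D$, but the $D$ balls of radius $3$ around the children of the root give $\kappa\geq(3^{1/3}-o(1))D$.

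Most of the paper is spent on Theorem~\ref{main}(i). As in~\cite{M14,M19}, we finish the embedding with a matching, having first used other parts of the tree to cover the vertices which are unsuitable for that matching. The main difficulty is to cover these vertices without losing a constant factor in $p$. We do this in rounds. In round $j$, each remaining vertex is approached along a path of length $j+1$, and~\eqref{cover} for balls of radius $j+1$ supplies Hall's condition. For trees with few leaves we also construct a linking system, in the sense of~\cite{HMMP,CLZ}, of depth $o(\log n)$. Shallower systems were found in~\cite{CLZ} when $p=C\log n/n$ and $C$ is large. Ours must exist at the sharp threshold, and we obtain it from a character bound for the symmetric group.

Section~\ref{prelim} collects our tools. In Section~\ref{balls} we prove the lower bounds and deduce Theorem~\ref{degrees}. Section~\ref{reveal} explains how the random graph is revealed, and Section~\ref{capturesec} how a small set of vertices is covered. Section~\ref{leafy} proves Theorem~\ref{main}(i) for trees in which almost every vertex is a leaf. The other trees are embedded in Section~\ref{rest}, using three structures built in Section~\ref{structures}.

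\section{Preliminaries}\label{prelim}

\subsection{Notation}
An event holds \emph{almost surely} if its probability tends to $1$ as $n\to\infty$. Logarithms are natural unless a base is shown. For a vertex set $Y$, let $\Gamma(Y)$ be the set of vertices with a neighbour in $Y$, and let $N(Y)=\Gamma(Y)\setminus Y$. Two sets are \emph{joined} if there is an edge between them. For a function $c$ on vertices, $c(S)=\sum_{x\in S}c(x)$. A \emph{perfect $c$-matching} from $A$ to $U$ is a partition of $U$ which gives each $x\in A$ exactly $c(x)$ of its neighbours.

The tree $T$ has an arbitrary root, and a \emph{leaf} is a vertex without children. The \emph{height} of a vertex is the length of the longest descending path from it, and $n_j$ is the number of vertices with height at least $j$. Writing $\Delta=\Delta(T)$, we have
\begin{equation}\label{heights}
n_j\leq(\Delta+1)n_{j+1}\quad\text{whenever }n_j\geq2.
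\end{equation}
A ball of radius $r\geq1$ in $T$ has at most $1+\Delta^r$ vertices. Covering $T$ by one ball of radius $1$ and $n-\Delta-1$ single vertices shows that $\kappa(T)\geq\Delta$.

\subsection{Expanders}
The first lemma is a weighted form of~\cite[Lemma 3.1]{M14}.

\begin{lemma}\label{prune}
Let $a,m>0$ and let a graph have positive vertex weights $\mu$. Suppose that $\mu(N(Y))>a\mu(Y)$ whenever $m\leq\mu(Y)\leq2m$. Then we can delete a set of weight less than $m$ so that, in the remaining graph, $\mu(N(Y))\geq a\mu(Y)$ whenever $\mu(Y)\leq m$.
\end{lemma}
\begin{proof}
Delete a maximal set $Y_0$ with $\mu(Y_0)\leq2m$ and $\mu(N(Y_0))\leq a\mu(Y_0)$. Then $\mu(Y_0)<m$, so a set violating the conclusion could be added to $Y_0$.
\end{proof}

\begin{defn}
A vertex set $X$ in a forest $S$ is \emph{$\lambda$-closed} if each component of $S-X$ has either one neighbour in $X$, or two neighbours in $X$ which are at distance at least $\lambda$. A vertex of $X$ is \emph{pending} if it has a neighbour outside $X$.
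\end{defn}

We need a version of the embedding method of Friedman and Pippenger~\cite{FP} and Haxell~\cite{Hax}, with the rollback step developed in~\cite{Gle,M19,DKN}.

\begin{lemma}\label{extend}
Let $D\geq3$, $M\geq m\geq1$ and $\lambda\geq2\log_DM+5$ be integers. Let $X$ be $\lambda$-closed in a forest $S$, and suppose each vertex lies in at most $D$ edges outside $S[X]$. Let $S[X]$ be embedded in a graph, let $I$ be the image of the pending vertices, and let $F$ be a set of unused vertices. Suppose that
\begin{enumerate}
\item[(a)] $|\Gamma(Y)\cap F|\geq D|Y|$ for all $Y\subset I\cup F$ with $|Y|\leq2m$, and
\item[(b)] any two disjoint subsets of $I\cup F$ with sizes $m$ and $M$ are joined.
\end{enumerate}
Then the embedding extends, using vertices of $F$, to a $\lambda$-closed set $X'$ for which the following holds, where $F'$ is the unused part of $F$. Either $X'=V(S)$ or $|F'|<4M+3Dm+\lambda$. Moreover, $|\Gamma(Y)\cap F'|\geq D|Y|$ for all $Y\subset F'$ with $|Y|\leq2m$.
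\end{lemma}
\begin{proof}
Start with $F'=F$, and give each $v\in I\cup F$ a credit $c(v)=D$. We keep the submodular function $f(Y)=|\Gamma(Y)\cap F'|-c(Y)$ non-negative on subsets of $I\cup F$ of size at most $2m$.

Suppose that $c(v)>0$ and $|F'|\geq M+3Dm$. By (b), $f(Y)>0$ if $m\leq|Y|\leq2m$. Consider the sets $Y\not\ni v$ with $|Y|\leq2m$ and $f(Y)=0$. They have size less than $m$, so by submodularity they are closed under unions. Let $Y^*$ be the largest. As $f(Y^*\cup\{v\})\geq0$, some neighbour $u\in F'$ of $v$ lies outside $\Gamma(Y^*)$. We may then \emph{attach} $u$ to $v$, removing $u$ from $F'$ and lowering $c(v)$ by $1$, and $f$ stays non-negative. Undoing an attachment at any later time also keeps $f$ non-negative.

While $|F'|\geq4M+3Dm+\lambda$, take an unembedded component. Unless it has two embedded neighbours at distance exactly $\lambda$, embed one more of its vertices by an attachment. Otherwise, grow a tree from the image of each of the two neighbours. Give these trees depths $\lfloor(\lambda-1)/2\rfloor$ and $\lceil(\lambda-1)/2\rceil$, one vertex at depth $1$, and $M$ vertices in the last level. This takes at most $3M+\lambda$ attachments. By (b), the last levels are joined. Keep the resulting path of length $\lambda$ and undo the other attachments. In both cases the embedded set remains $\lambda$-closed and the vertices of $F'$ have full credit.
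\end{proof}

We also use the following theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov.

\begin{theorem}[\cite{DMMPS}]\label{ham}
For every sufficiently large constant $C$, a graph with $u\geq3$ vertices is Hamiltonian if $|N(Y)|\geq C|Y|$ whenever $|Y|<u/2C$, and any two disjoint sets of size at least $u/2C$ are joined.
\end{theorem}

\subsection{Probabilistic results}
We use Chernoff's bounds freely, together with the following extension.

\begin{theorem}[\cite{PS,IK}]\label{chernoff}
Let $M$ be a random subset of an $N$-element set with $\mathbb P(Y\subset M)\leq\pi^{|Y|}$ for all $Y$. Then $\mathbb P(|M|\geq(\pi+\zeta)N)\leq e^{-2\zeta^2N}$ for all $\zeta>0$.
\end{theorem}

\begin{lemma}\label{randexp}
Let $a>0$. Suppose each of $N$ vertices independently chooses a uniformly random set of $g$ neighbours in a set of size $s$, where $g\geq4(a+1+\log(1+aN/s))$. With probability at least $1-2g2^{-g}$, every set $Y$ of these vertices has $|\Gamma(Y)|\geq\min\{a|Y|,s/4\}$.
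\end{lemma}
\begin{proof}
Otherwise, some set of size $z$, with $1\leq z<s/4$, contains the neighbourhoods of $y=\lceil z/a\rceil$ vertices. With $x=s/z$, this has probability at most
\[
\binom sz\binom Nyx^{-gy}\leq x^{(2a+2+\log(1+aN/s)-g)y}\leq2^{-gy}.
\]
Each $y$ arises from at most $g$ values of $z$.
\end{proof}

\subsection{Dividing trees}

\begin{lemma}\label{closure}
Let $X$ be a $\lambda$-closed set in $T$ containing the root, and let $Z\subset V(T)$. There is a $\lambda$-closed set $X'\supset X\cup Z$ with $|X'\setminus X|\leq3\lambda|Z|$. Each vertex of $X'\setminus(X\cup Z)$ is an ancestor of a vertex of $X\cup Z$, and lies on a path of length less than $\lambda$ each of whose ends is in $X\cup Z$ or has degree at least $3$.
\end{lemma}
\begin{proof}
Add the vertices $z\in Z$ one at a time. If the component containing $z$ has two neighbours, add also the vertex nearest to $z$ on the path between them. Every new component has at most two neighbours, and at most three of them have two. Whenever these two are at distance less than $\lambda$, add the path between them.
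\end{proof}

\begin{lemma}\label{paths}
For each $j\geq0$, $T$ contains at least $n_{j+1}/(2j+4)$ disjoint descending paths of length $j+1$ whose bottom vertices have at most one child.
\end{lemma}
\begin{proof}
Join each vertex which is not a leaf to one child of greatest height. This divides $T$ into descending paths, which we call strands. Cut each strand, starting from the bottom, into segments with $j+2$ vertices, discarding any remainder. A strand with $k$ vertices has $\max\{0,k-j-1\}$ vertices of height at least $j+1$, so there are at least $n_{j+1}/(j+2)$ segments.

Suppose the bottom vertex of a segment has two or more children. One of them starts another strand, with $k$ vertices say. If $k\leq j+1$, append that strand to the segment and remove the top $k$ vertices of the segment. Otherwise, discard the segment and charge it to the lowest segment of that strand, which ends in a leaf and so is kept. No strand is used twice in these ways, so at least half of the segments remain.
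\end{proof}

\section{Covers by balls}\label{balls}

In this section sums over $i$ run over the balls with positive radius.

\begin{prop}\label{lower}
Fix $0<\e<1/2$ and suppose that $a=(1-\e)\kappa(T)\geq\max\{\log n,\Delta\}$. Then $G=\GG(n,1-e^{-a/n})$ almost surely contains no copy of $T$.
\end{prop}
\begin{proof}
Let $a_1=(1+\e/2)a$ and $a_2=(1+\e)a$. As $a_2<\kappa(T)$, there is a cover by $s$ balls with $\sum_ia_2^{r_i}<n\tau$, where $\tau=\log(n/s)$. Counting vertices gives $1-e^{-\tau}\leq\sum_i\Delta^{r_i}/n\leq\tau/(1+\e)$, so $\tau\geq\e$.

If $a<\log^2n$, we first reduce the radii. Let $R=\lceil(\log\log n)^2\rceil$. The balls with radius more than $R$ contain at most $2(1+\e)^{-R}n\log n=o(n)$ vertices, so $s\geq n/4a^R$. Replace each ball of radius $r>3R$ by at most $2a^{r-3R}$ balls of radius $3R$. There are $o(s)$ new balls, and they contribute $o(n)$ to $\sum_ia_1^{r_i}$.

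Whatever the value of $a$, we now have a cover with $\sum_ia_1^{r_i}\leq n\tau$ and $\tau=\log(n/s)\geq\e/2$, in which $a/\tau\to\infty$ and every radius is at most $a/\tau$. If $T\subset G$, then balls in $G$ with the same positive radii miss at most $s$ vertices.

Almost surely, the vertices of $G$ with degree more than $a_1-1$ have total degree at most $E$, where $E=0$ if $a\geq\log^2n$ and $E=n^{1-\Omega(1)}$ otherwise. Then $|Y\cup N(Y)|\leq a_1|Y|+E$ for all $Y$. Given centres in $G$, let $V_1$ be the union of the balls around them with radii $r_i-1$. Iterating the last inequality gives
\begin{equation}\label{V1}
|V_1|\leq\sum_ia_1^{r_i-1}+o(n/a)\leq(1-\e/4)n\tau/a.
\end{equation}

Fix the centres and find $V_1$ by breadth first search. If~\eqref{V1} holds, then the vertices outside $V_1$ independently have no neighbour in $V_1$, each with probability at least $e^{-(1-\e/4)\tau}$. Let $\mu=s(n/s)^{\e/4}\geq e^{\e^2/8}s$. The probability that~\eqref{V1} holds and at most $s$ vertices are missed is thus $e^{-\Omega(\mu)}$.

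Let $s'\leq s$ be the number of positive radii. As $n/s'\geq a/\tau$, the number of choices for the centres is at most $\binom{na/\tau+s'}{s'}\leq(n/s')^{3s'}$. Since $n/s'\to\infty$, we have $s'\log(n/s')=o(s'(n/s')^{\e/4})=o(\mu)$, and a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Assume $\e<1$, and write $\kappa=\kappa(T)$. In both parts, concavity gives $p\leq1-\exp(-(1-\e)\max\{\log n,\kappa\}/n)$. If $(1-\e/2)\kappa\leq\log n$, then almost surely there is an isolated vertex. If $(1-\e/2)\kappa\geq\max\{\log n,\Delta\}$, then Proposition~\ref{lower} applies. So suppose that $\Delta>(1-\e/2)\kappa>\log n$.

In (ii), $\Delta\geq C\log n$ and $\Delta\geq(1+\e/2)np$. For large $C$, almost surely no vertex has degree at least $\Delta$. In (iii), either there is almost surely an isolated vertex or we may assume $np\geq(1-\e/4)\log n$. As $\Delta\geq(1+\e/2)enp$, a given vertex then has degree at least $\Delta$ with probability at most $e^{-np}(enp/\Delta)^\Delta\leq e^{-(1+\e)np}=o(1/n)$.
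\end{proof}

\begin{proof}[Proof of Theorem~\ref{degrees} from Theorem~\ref{main}]
It is enough to show that $\kappa_1\leq\kappa\leq100k$, where $k=\max\{\kappa_1+2,k_0\}$ and $k_0$ is a large absolute constant. Note that $k\geq\Delta$. The set $S$ of the $s$ vertices with largest degree has $|N(S)|\geq\sum_{j\leq s}(d_j-2)$. Using balls of radius $1$ around $S$ and single vertices elsewhere gives $\kappa\geq\kappa_1$.

Suppose that some cover by $s$ balls has $\sum_i(100k)^{r_i}<n\tau$, where $\tau=\log(n/s)$. Its balls of positive radius can be covered by $tn/k$ balls of radius $1$, where $t\leq2\sum_ik^{r_i}/n$. These miss at most $s$ vertices, so the definition of $\kappa_1$ gives
\[
e^{-t}\leq e^{-\tau}+3t/k.
\]
If $\tau\leq4\log k$, then $t\leq\tau/50$ and $e^{-t}-e^{-\tau}\geq k^{-0.08}\tau/(2+2\tau)>3t/k$, a contradiction. Otherwise, let $R=\lfloor\tau/(2\log k)\rfloor\geq2$. Treating the radii up to $R$ and above $R$ separately gives $t\leq2e^{-\tau/2}+2\tau100^{-R-1}\leq0.01\log k$, again a contradiction.
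\end{proof}

The bounds on $\kappa_1$ stated in the introduction hold because $n-\sum_{j\leq s}(d_j-2)$ is at least each of $s$, $n-\Delta s$ and the number of vertices with degree at least $2$.

\section{Revealing the random graph}\label{reveal}

We now begin the proof of Theorem~\ref{main}(i). Fix $0<\e<1/100$, and let
\[
d=\lceil\max\{\log n,\kappa(T)\}\rceil,\qquad\hd=\lceil(1+\e)d\rceil,\qquad q=1-e^{-\e d/n}.
\]
Then $\Delta\leq d$ and~\eqref{cover} holds for every cover. We may assume $d=O(n)$, as otherwise no $p\leq1$ satisfies the hypothesis, so $q=\Theta(d/n)$. Implicit constants may depend on $\e$ and on this bound.

Let $d_0=(1+4\e)d$. Let $G_0$ be the multigraph with a Poisson number of edges, of mean $d_0/n$, on each pair, and a Poisson number of loops, of mean $d_0/2n$, at each vertex. Let $G_1,\ldots,G_5$ be copies of $\GG(n,q)$, with all of these choices independent. The simple graph underlying their union is $\GG(n,1-e^{-(1+9\e)d/n})$. As $\e$ is arbitrary, it suffices to embed $T$ in this union. Passing to a subsequence, we may assume that $n_1=o(n)$ or $n_1=\Omega(n)$.

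First reveal the degrees of $G_0$. A vertex is \emph{normal} if its degree is within $d^{2/3}$ of $d_0$, and $B_*$ is the set of other vertices. For some $\eta=\eta(\e)\in(0,1)$, almost surely all degrees lie between $2\eta d$ and $10d$, and $|B_*|\leq n\exp(-d^{1/4})$. Given its degrees, $G_0$ is formed by a uniformly random pairing of half-edges.

\subsection{Draws}
Each vertex will be either \emph{fresh} or \emph{stale}. Initially only $B_*$ is stale. Vertices become stale when they are used, and at other times when we say so. As long as we are revealing $G_0$, the number of stale vertices will be bounded by a fixed function which is $o(n)$.

A \emph{probe} from a stale vertex $v$ reveals the partner of an unrevealed half-edge at $v$, and \emph{hits} the vertex containing that partner. There are two kinds of probe. An \emph{attempt} succeeds if it hits a fresh vertex. That vertex then becomes stale, and is a \emph{spare neighbour} of $v$ until it is used. A successful attempt is called a \emph{draw}, and to draw from $v$ we make attempts until one succeeds. A \emph{scanning probe} does not change the status of any vertex.

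There are $o(nd)$ probes in all. Given the past, each hits any specified vertex with probability at most $20/n$, and the same bound holds for the outcome of each draw. As $d\geq\log n$, there is some $\xi=o(1)$ such that almost surely no vertex is hit more than $\xi d$ times or makes more than $\xi d$ unsuccessful attempts. We abandon the construction if this, or any later almost sure statement, fails. All probability estimates refer to outcomes in which it has not been abandoned. We therefore have the following properties.
\begin{enumerate}
\item[(P1)] Any vertex can make $\eta d$ draws. A normal vertex can make a total of $(1+3\e)d$ draws and scanning probes.
\item[(P2)] Let $u$ be a normal vertex which has made at most two draws and no scanning probes. Given the past, the next probe hits $u$ with probability at least $(1-o(1))/n$.
\end{enumerate}

Let $h=\lceil0.6\log_2n\rceil$ and $\lambda_0=2h+3$. We will always begin by embedding a $\lambda_0$-closed set $X_0\subset V(T)$ which contains the root and has size at most $\log^{33}n$. If a component of $T-X_0$ has two neighbours, then they are connected by a descending path. The lowest $\lambda_0$ edges of this path form a \emph{link}. There are at most $|X_0|$ links.

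To embed a set of vertices \emph{by draws}, take them in order of depth. If the parent of a vertex is embedded, place the vertex on a spare neighbour of the image of its parent, drawing one if necessary. If not, place it on any fresh vertex. The one exception is that the interior of a link is embedded all at once, when its first vertex is reached. At that point both ends of the link will have been embedded, on normal vertices. Draw a neighbour from each, and from these neighbours grow complete binary trees of depth $h$ by draws. Make one attempt from each leaf of the first tree. By (P2), one of them hits a leaf of the second tree with probability at least $1-\exp(-n^{0.2}/2)$, giving a path of length $\lambda_0$. The other vertices drawn here remain stale and unused, and are no longer regarded as spare. There are $o(n)$ of them over all links.

We do not distinguish an embedded vertex from its image when speaking of probes.

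\subsection{Scanning}
For an embedded vertex $x$, let $a(x)$ and $e(x)$ be its current numbers of embedded and unembedded children. To \emph{scan} $x$ is to make $k(x)=\lfloor(1+2\e)d\rfloor-a(x)$ scanning probes from it.

\begin{lemma}\label{scan}
For each $\beta>0$ there is $\zeta>0$ such that the following holds. Let $A$ be a set of embedded vertices with normal images, where each $x\in A$ has made at most $a(x)+2$ draws. Scan the vertices of $A$. Almost surely, every $S\subset A$ with $e(S)\leq(1-\beta)n$ hits at least $e(S)+\zeta\min\{d|S|,n\}$ fresh vertices.
\end{lemma}
\begin{proof}
Let $s=|S|$ and $t=ds/n$, and let $\sigma>0$ be small in terms of $\e$. Suppose $t\leq\sigma$. A probe from $S$ hits a vertex which is stale, or was already hit from $S$, with conditional probability at most $50\sigma$. This happens $\e ds$ or more times with probability at most $2^{2ds}(50\sigma)^{\e ds}\leq n^{-2s}$. Almost surely, then, all such sets hit at least $k(S)-\e ds\geq e(S)+\e ds/2$ fresh vertices.

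Suppose $t>\sigma$. As $a(S)=o(n)$, we have $k(S)\geq(1+3\e/2)tn$. By (P2), $S$ misses any given set $Y$ of fresh vertices with probability at most $e^{-(1+\e)t|Y|}$. There are $2^{o(n)}$ sets $S$, so by Theorem~\ref{chernoff} almost surely each hits at least $(1-e^{-(1+\e)t}-2\zeta)n$ fresh vertices. On the other hand, $T$ is covered by the balls of radius $1$ around $S$ together with single vertices, using at most $n-e(S)$ balls. By~\eqref{cover}, $e(S)\leq(1-e^{-t})n$. It remains to choose $\zeta\leq\e/2$ so that $\max\{e^{-t},\beta\}\geq e^{-(1+\e)t}+3\zeta$ for all $t\geq\sigma$.
\end{proof}

\section{Covering a small set of vertices}\label{capturesec}

\begin{defn}
A \emph{$j$-net} for an unused stale vertex $b$ is a tree of depth $j$, rooted at $b$ and grown by draws, whose vertices are all unused. Every vertex at depth less than $j$ has $\hd$ children, except that if $b\in B_*$ and $j\geq1$ then $b$ has $\lfloor\eta d/2\rfloor$ children. The vertices at depth $j$ are the \emph{tips}.
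\end{defn}

If an embedded vertex $x$ is adjacent to a tip, then a descending path of length $j+1$ from $x$ can be embedded through the net so that it ends on $b$. The other vertices of the net remain spare neighbours of their parents in the net. A vertex which already has $\hd$ children in the net thus has enough spare neighbours for its children in $T$.

We now set aside parts of $T$ for this purpose. Let $j_0\leq\log d$ be a non-negative integer and let $(\log d)^{-10}\leq\theta\leq1/2$. Suppose that
\begin{equation}\label{rate}
n_{j_0+1}\geq n^{\e/8}\qquad\text{and}\qquad n_{j_0+1}\hd^{\,j_0+1}\geq n\log^{20}d.
\end{equation}
The \emph{colours} are the integers $j$ with $j_0\leq j\leq\log n$ and $n_{j+1}\geq n^{\e/8}$. For each colour, let $\QQ_j$ be the family of paths from Lemma~\ref{paths}.

Given $Q\subset V(T)$, repeatedly cut off a minimal descendant subtree containing more than $|Q|/\log^{30}n$ remaining vertices of $Q$. The roots of these subtrees form a set of size at most $\log^{30}n$, whose removal leaves at most $|Q|/\log^{30}n$ vertices of $Q$ in each component. Do this for the set of top vertices of each $\QQ_j$, and apply Lemma~\ref{closure} to obtain $X_0$. All vertices of $X_0$ and of the links have height more than $j_0$.

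Independently, give each component of $T-X_0$ which contains a vertex of height more than $j_0$ the colour $j$ with probability $\theta/(j+2)^2$, for each $j$, and otherwise leave it uncoloured. Each vertex is coloured with probability at most $\theta$. By Chernoff's bound, almost surely for every colour $j$ at least
\[
m_j=\frac{\theta n_{j+1}}{4(j+2)^3}
\]
paths of $\QQ_j$ lie in components of colour $j$ and avoid the links. Call these paths \emph{usable}.

\begin{lemma}\label{capture}
Fix such a colouring, with $o(n)$ coloured vertices. Suppose that $X_0$ is embedded and no coloured vertex is. Let $B$ be a set of at most $m_{j_0}/8$ vertices with disjoint $j_0$-nets. Using $G_1$ and $o(n)$ draws, we can almost surely embed all the coloured components so that every vertex of $B$ is used.
\end{lemma}
\begin{proof}
Take the colours $j$ in increasing order. Suppose that at most $m_j/8$ vertices of $B$ remain, and that they have disjoint $j$-nets. Embed the components of colour $j$ by draws, with the following change. Whenever the top of a usable path is embedded, reveal its edges in $G_1$ to the tips of the remaining nets. These pairs have not been revealed before. If there is such an edge, embed the path through that net. The vertex placed in $B$ has at most one child, so (P1) is respected.

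Let $\pi=q\eta\hd^j/3$. If $b$ vertices remain, then such a trial succeeds with probability at least $1-e^{-\pi b}\geq\min\{1,\pi b\}/2$. With probability $1-e^{-\Omega(m_j)}$, we therefore have $\pi b<1$ after $\lceil m_j/2\rceil$ trials. From then on, each trial lowers $b$ by at least $\pi b/2$ in expectation, so the final value of $b$ has expectation at most $ne^{-\pi m_j/5}$. By~\eqref{heights} and~\eqref{rate},
\[
\pi m_j=\Omega\left((j+2)^{-3}(1+\e/2)^{j-j_0}\log^{10}d\right),
\]
which exceeds $15(j+2)\log\hd$. By Markov's inequality, $b\leq n\hd^{-2(j+2)}$ except with probability $\hd^{-(j+2)}$. The error probabilities sum to $o(1)$.

If $b\geq1$, it follows that $j+1\leq\log n$ and $n_{j+2}\geq n\hd^{-(j+2)}\geq\sqrt n$. Thus $j+1$ is a colour, and $b\leq n_{j+2}\hd^{-(j+2)}\leq m_{j+1}/8$. Extend the remaining nets by one level, using at most $n\hd^{-j-3}$ draws, and continue. Once $b=0$, embed any remaining coloured components by draws.
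\end{proof}

\section{Proof of Theorem~\ref{main} when $n_1=o(n)$}\label{leafy}

Here almost every vertex of the random graph must be used for a leaf. We first identify a set $B_0$ of vertices which the leaves cannot cover. In round $j\geq1$ we cover most of what remains of it, using subtrees of height $j$ held back for the purpose. We continue until nothing is left, or there is enough room to use Lemma~\ref{capture}.

\subsection{Dividing the tree}
Let $K=\log(n/n_1)$, so that $K\to\infty$ and $K\leq\log(d+1)$. Let $J\geq0$ be maximal such that
\begin{equation}\label{tight}
n^{\e/4}\leq n_j\leq K^{30}n/\hd^j\quad\text{and}\quad n_{j+1}\leq K^{-60}n/d^j\qquad\text{for all }1\leq j\leq J.
\end{equation}
By~\eqref{heights}, $n_j\hd^j\geq(1+\e/2)^jn$ for $j\leq J$, so $J=O(\log K)$. The root has height more than $J$. If $J\geq1$, then $K\sim\log d$. Hence $K_j=\log(n/n_{j+1})$ satisfies $K\leq K_j\leq K^2$ for $0\leq j\leq J$.

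Let $\ell_j(x)$ be the number of children of $x$ with height $j$, and call $x$ \emph{$j$-rich} if $\ell_j(x)\geq K^{50}$. Let $A_J$ be the set of $J$-rich vertices. For $j=J-1,\ldots,0$, let $A_j$ be the set of $j$-rich vertices of height $j+1$ whose parent is in $A_{j+1}$. These sets are disjoint. For $S\subset A_j$, write
\[
t_j(S)=|S|d^{j+1}/n.
\]

\begin{claim}\label{coverclaim}
Let $0\leq j\leq J$, $S\subset A_j$ and $r=\ell_j(A_j\setminus S)$. Then
\[
t_j(S)+\frac{rd^j}{n}+o(1)\geq\log\frac{n}{r+K^{52}n_{j+1}}.
\]
Furthermore, all but $o(n)$ vertices of $T$ are leaves with parent in $A_0$.
\end{claim}
\begin{proof}
For each $k$ with $j\leq k\leq J$, take a ball of radius $k$ around every vertex of height more than $k$, and around every vertex of height $k$ whose parent is not $k$-rich. This gives at most $2K^{50}n_{k+1}$ balls for each $k$. By~\eqref{tight}, they contribute $o(n)$ in total to the left side of~\eqref{cover}.

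Let $v$ be in none of these balls, and let $y_{J+1}$ be its lowest ancestor of height more than $J$. The ball of radius $J$ around $y_{J+1}$ misses $v$. The path from $y_{J+1}$ to $v$ is therefore $y_{J+1}y_J\ldots y_0$, where $y_k$ has height $k$ for $k\leq J$. For $j\leq k\leq J$, no ball of radius $k$ was placed around $y_k$, so $y_{k+1}$ is $k$-rich. Thus $y_{j+1}\in A_j$.

We now complete the cover with balls of radius $j+1$ around $S$, and balls of radius $j$ around the $r$ children of height $j$ of $A_j\setminus S$. The inequality follows from~\eqref{cover}. When $j=0$, the balls in the first paragraph contain $o(n)$ vertices, which gives the last statement.
\end{proof}

Let $\theta=K^{-8}$. By the maximality of $J$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] $n_{J+1}<n^{\e/4}$. Let $X_0$ consist of the root, and colour nothing.
\item[(b)] $n_{J+1}\geq n^{\e/4}$ and $n_{J+1}>K^{30}n/\hd^{J+1}$. Let $j_0=J$.
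\item[(c)] $n^{\e/4}\leq n_{J+1}\leq K^{30}n/\hd^{J+1}$ and $n_{J+2}>K^{-60}n/d^{J+1}$. Let $j_0=J+1$, noting that $n_{J+2}\geq K^{-90}n_{J+1}$.
\end{enumerate}
In (b) and (c), condition~\eqref{rate} holds. Indeed, this is immediate unless we are in (b) with $K<\frac12\log d$, and then $J=0$ and $n_1\hd\geq n\sqrt d$. In these two cases choose $X_0$ and the colouring as in Section~\ref{capturesec}.

For $1\leq j\leq J$ and $x\in A_j$, \emph{mark} a uniformly random set of $c(x)=\lceil\theta\ell_j(x)\rceil$ children of $x$ with height $j$. For $x\in A_0$, let $c(x)=\ell_0(x)$. In all cases $c(x)\geq K^{42}$. A vertex is \emph{delayed} if it is coloured, is marked, or has a marked ancestor. This has probability at most $(2J+1)\theta\leq K^{-7}$. Let $A'_j$ be the set of vertices in $A_j$ which are not delayed. For $j<J$, the parents of $A'_j$ lie in $A'_{j+1}$. The subtrees below the marked children of vertices in $\bigcup_jA'_j$ are disjoint and uncoloured.

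Order $A_j$ by decreasing $\ell_j$, and let $A_j^{\rm top}$ consist of its first $s_j=\lceil K^3n/d^{j+1}\rceil$ vertices, or all of them if there are fewer. By Markov's inequality, and Chernoff's bound for the last item, we may fix the colouring and marking so that the following also hold.
\begin{itemize}
\item For each $j$, the delayed vertices account for at most a proportion $K^{-5}$ of $|A_j^{\rm top}|$, and at most a proportion $K^{-5}$ of $\ell_j(A_j\setminus A_j^{\rm top})$.
\item There are $o(n)$ delayed vertices.
\item Each vertex of $X_0$ has at most $\e d/2$ coloured children.
\end{itemize}

\begin{claim}\label{survive}
Let $0\leq j\leq J$, $S\subset A'_j$ and $r=\ell_j(A'_j\setminus S)$. If $rd^j\leq n$, then
\[
t_j(S)\geq\log\frac{n}{r+K^{52}n_{j+1}}-4.
\]
\end{claim}
\begin{proof}
If $|S|\geq s_j/2$, then $t_j(S)\geq K^3/2\geq K_j$. Otherwise, we may assume that $S$ is an initial segment of $A'_j$, as this minimises $r$. Then $S\subset A_j^{\rm top}$. Let $S'$ consist of $S$ and the delayed vertices of $A_j^{\rm top}$. If there are any of these then $s_j\geq K^5$, so in any case $t_j(S')\leq t_j(S)+2K^{-2}$. Also $\ell_j(A_j\setminus S')\leq2r$. Apply Claim~\ref{coverclaim} to $S'$.
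\end{proof}

\subsection{The rounds}
Embed $X_0$ by draws, followed by the uncoloured vertices of height more than $J$ and the sets $A'_J,\ldots,A'_0$. Let $a(x)$ be the number of embedded children of $x$ at this point. Let
\[
\alpha=1+3\e/4,\qquad\tau_{-1}=0,\qquad\tau_j=t_j(A'_j).
\]
An embedded child of a vertex in $A'_j$ lies in $A'_{j-1}$ or has height more than $j$. By~\eqref{tight}, and as $n_1=o(n)$, we get
\begin{equation}\label{spent}
a(A'_j)d^j/n\leq\tau_{j-1}+1\qquad(0\leq j\leq J).
\end{equation}
This says that the edges at $A'_j$ which are unavailable in round $j$ are essentially those which carry $A'_{j-1}$. Their loss will cancel with the progress made in the earlier rounds.

Let $b_j^*=n_{j+1}e^{-\e K_j/2}$ for $0\leq j\leq J$. Let $b_J=b_J^*$ and
\[
b_j=K^{2j+2}ne^{-\alpha\tau_j}\qquad(-1\leq j<J).
\]
For $0\leq j<J$, Claim~\ref{survive} and~\eqref{tight} give $K_j-O(\log K)\leq\tau_j\leq K^{30}$. As $K^{2J}=e^{o(K)}$, we have $b_j\leq b_j^*$ and $\log(n/b_j)\leq2K^{30}$ for all $0\leq j\leq J$. By~\eqref{tight},
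\begin{equation}\label{small}
b_j^*\hd^{j+1}\leq K^{30}e^{-\e K/2}n\qquad(0\leq j<J),
\end{equation}
and this also holds for $j=J$ in case (c).

Let $B_{-1}$ be the set of unused normal vertices. Round $j$, for $0\leq j\leq J$, starts with a set $B_{j-1}$ of at most $b_{j-1}$ unused normal vertices, and forms a bipartite graph $\mathcal H_j$ between $A'_j$ and $B_{j-1}$.
\begin{itemize}
\item In round $0$, scan $A'_0$, and join $x$ to the vertices of $B_{-1}$ which it hits.
\item In round $j\geq1$, extend the nets of $B_{j-1}$ to depth $j$. Then make $d-a(x)$ attempts from each $x\in A'_j$, and join $x$ to $b$ if one of them hits a tip of the net of $b$.
\end{itemize}
By~\eqref{tight} and~\eqref{small}, the rounds make $o(n)$ draws in total. Let $\beta>0$ be a constant which is small in terms of $\e$.

\begin{claim}\label{hall}
Almost surely, in every round $j$, each $Y\subset B_{j-1}$ with $b_j\leq|Y|\leq\beta n$ satisfies $c(\Gamma(Y))\geq|Y|$ in $\mathcal H_j$.
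\end{claim}
\begin{proof}
In round $0$, each $x$ makes at least $(1+\e)(d-a(x))$ probes. In later rounds each net has at least $(1+\e)d^j$ tips. By (P2) and~\eqref{spent}, given sets $S\subset A'_j$ and $Y\subset B_{j-1}$ are therefore not joined with probability at most
\[
\exp\big(-\alpha|Y|(t_j(S)-\tau_{j-1}-1)\big).
\]
If a set $Y$ of size $y$ violates the claim, then $Z=\Gamma(Y)$ has $c(Z)<y$, so $|Z|\leq K^{-42}y$. Since $\log(n/y)\leq2K^{30}$, there are at most $e^y$ choices for $Z$. There are at most $(eb_{j-1}/y)^y$ choices for $Y$. The terms in $\tau_{j-1}$ cancel, and the probability of a violation with size $y$ is at most $\psi^y$, where
\[
\psi=e^4K^{2j}\,\frac ny\,\max_{Z:\,c(Z)<y}\exp\big(-\alpha t_j(A'_j\setminus Z)\big).
\]

Suppose first that $y<b_j^*$, so that $j<J$. By~\eqref{small}, $t_j(Z)\leq1$. As $y\geq b_j$, we get $\psi\leq e^6K^{-2}$.

Suppose next that $y\geq b_j^*$ and $j\geq1$. Then $r=\ell_j(Z)\leq K^8y$ and $y\leq b_{j-1}^*\leq e^{-K}n$, and $rd^j\leq n$ by~\eqref{small}. Claim~\ref{survive} gives
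\[
\psi\leq K^{2j+60}\left((y/n)^{3\e/4}+e^{-\e K_j/4}\right)\leq1/K.
\]
Finally, if $y\geq b_0^*$ and $j=0$, then $r<y$, and Claim~\ref{survive} gives $\psi\leq e^{10}(y/n)^{3\e/4}+o(1)$. This is at most $1/2$ if $\beta$ is small, and is $o(1)$ for $y\leq\sqrt n$. Summing over $y\geq1$ and over the $O(\log K)$ rounds proves the claim.
\end{proof}

To finish round $0$, choose $Y_0\subset B_{-1}$ to maximise $|Y_0|-c(\Gamma(Y_0))$ subject to $|Y_0|\leq\beta n$, taking $Y_0=\emptyset$ if the maximum is $0$. By Claim~\ref{hall}, $|Y_0|\leq b_0$. Let $Z_0=\Gamma(Y_0)$. Each $S\subset Z_0$ has at least $c(S)$ neighbours in $Y_0$, as otherwise removing them would improve $Y_0$. By Hall's theorem, we can embed all the leaf children of $Z_0$ in $Y_0$. Let $B_0$ be the rest of $Y_0$, and make it stale. The choice of $Y_0$ also gives
\begin{equation}\label{hostside}
c(\Gamma(Y)\setminus Z_0)\geq|Y|\quad\text{for all }Y\subset B_{-1}\setminus Y_0\text{ with }|Y|\leq\beta n/2.
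\end{equation}

To finish round $j\geq1$, use Claim~\ref{hall} and the defect form of Hall's theorem. We can assign all but at most $b_j$ vertices of $B_{j-1}$ to neighbours in $\mathcal H_j$, so that each $x$ receives at most $c(x)$ of them. For each $b$ assigned to $x$, take a different marked child of $x$, and a descending path of length $j$ from it to a leaf. Embed this path through the net so that the leaf is placed on $b$. Let $B_j$ be the set of unassigned vertices.

\subsection{Completing the embedding}
In case (a), $b_J<1$, so $B_J$ is empty. Also $\log n=O(K_J)=O(\log^2d)$, so $B_*$ is empty. In cases (b) and (c), let $B=B_J\cup B_*$. We have $|B_J|\leq K^{90}e^{-\e K/2}n_{j_0+1}$ and $|B_*|\leq n\exp(-d^{1/4})$, while $n/n_{j_0+1}$ and $\hd^{\,j_0}$ are $\exp(O(\log^2d))$. Hence $|B|\leq m_{j_0}/8$ and, using~\eqref{small} in case (c), we can give $B$ disjoint $j_0$-nets with $o(n)$ draws. Apply Lemma~\ref{capture} to cover $B$.

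Now embed by draws every remaining vertex other than the leaf children of $A=A'_0\setminus Z_0$. There are $o(n)$ such vertices, by Claim~\ref{coverclaim} and as $o(n)$ vertices are delayed. After its scan, a vertex of $A'_0$ draws only for its coloured children, so (P1) is respected.

Let $U$ be the set of unused vertices. Then $U\subset B_{-1}\setminus Y_0$ and $|U|=c(A)$, and we need a perfect $c$-matching from $A$ to $U$ in $\mathcal H_0$. No vertex of $A$ has a neighbour in $Y_0$. Thus a neighbour of $x\in A$ which was fresh in round $0$ lies in $U$ unless it was drawn later. Each of the $o(n)$ later draws takes such a neighbour with conditional probability at most $40d/n$. Almost surely, then, each $x\in A$ loses $o(d)$ neighbours, and $o(n)$ are lost in total. In round $0$ we had $c(S)\leq e(S)\leq c(S)+n_1$ for all $S\subset A$. Lemma~\ref{scan}, applied with $\beta/8$, now gives
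\[
|\Gamma(S)\cap U|\geq c(S)\quad\text{for all }S\subset A\text{ with }c(S)\leq(1-\beta/4)n.
\]
If a larger set $S$ violates Hall's condition, then $c(A\setminus S)<\beta n/4$ and $U\setminus\Gamma(S)$ contains a set of $c(A\setminus S)+1$ vertices. This contradicts~\eqref{hostside}. The matching therefore exists, and completes the copy of $T$.\qed

\section{Absorbers, reservoirs and linking systems}\label{structures}

Throughout this section $\omega\to\infty$ sufficiently slowly, and
\[
\lambda=\lceil\log n/\omega^2\rceil,\qquad w=\lceil\omega n/\log n\rceil.
\]
In the first two lemmas we reveal part of a copy of $\GG(n,q)$. A later choice is \emph{oblivious} if it is made with no further information about that graph.

\subsection{Absorbers}
The following structure plays the role of the final matchings in~\cite{M14}, and of the matchmaking sets in~\cite{Gle,M19}.

\begin{lemma}\label{absorb}
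Let $c,s$ be positive integers with $qs\to\infty$, and let $P^0,R^0$ be disjoint vertex sets of sizes $s$ and $\lfloor cs/2\rfloor$. By revealing part of $\GG(n,q)$, we can almost surely find $P\subset P^0$ and $R\subset R^0$ with $u=c|P|-|R|\geq cs/3$, and call all but at most $ne^{-qs/20}$ of the vertices outside $P^0\cup R^0$ \emph{absorbable}, so that the following holds. For any oblivious choice of a set $U$ of $u$ absorbable vertices, there is almost surely a perfect $c$-matching from $P$ to $R\cup U$.
\end{lemma}
\begin{proof}
Reveal the bipartite graph between $P^0$ and $R^0$. With probability at least $1-4^{cs}e^{-qcs^2/10^4}$, any $s/100$ vertices of $P^0$ are joined to any $cs/100$ vertices of $R^0$. Give weight $c$ to each vertex of $P^0$ and weight $1$ to each vertex of $R^0$. Lemma~\ref{prune} applies with $a=2$ and $m=cs/50$. Let $P$ and $R$ be the sets that remain, so $|P|\geq0.98s$.

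Reveal the number of neighbours in $P$ of each vertex outside $P^0\cup R^0$, and call the vertex absorbable if this is at least $g=\lceil qs/2\rceil$. Each fails with probability at most $e^{-qs/10}$, so Markov's inequality gives the stated bound.

The vertices of $U$ have independent, uniformly random neighbourhoods of the revealed sizes. By Lemma~\ref{randexp} with $a=2/c$, almost surely $c|\Gamma(Y)|\geq2|Y|$ for all $Y\subset U$ with $|Y|\leq m$. Hence $c|\Gamma(Y)|\geq|Y|$ for all $Y\subset R\cup U$ with $|Y|\leq m$. Also, with probability at least $1-4^{cs}0.99^{gcs/100}$, any $s/100$ vertices of $P$ are joined to any $cs/100$ vertices of $U$.

Suppose $S\subset P$ violates Hall's condition, and let $Y=(R\cup U)\setminus\Gamma(S)$. By the choice of $P$ and $R$, $c|S|>m$. As $|Y|>c|P\setminus S|\geq c|\Gamma(Y)|$, also $|Y|>m$. But then $S$ is joined to $Y\cap R$ or to $Y\cap U$, a contradiction.
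\end{proof}

\subsection{Reservoirs}
We must embed a forest while leaving little more than $D/q$ vertices unused, where $D$ bounds its degrees. A single use of Lemma~\ref{extend} can leave too many. We therefore use a sequence of shrinking reservoirs, as in iterative absorption (see~\cite{BGKLMO}).

\begin{lemma}\label{reservoir}
Let $D\geq e^{\omega^3}$ and $u=o(n)$ be integers with $u\geq n/\log n$ and $qu\geq\omega^{2/5}D$. Let $V'$ be a set of $(1-o(1))n$ vertices. By revealing part of $\GG(n,q)$, we can almost surely find $W\subset V'$ with $|W|=o(n)$, and call at most $n/D$ vertices outside $W$ \emph{poor}, so that the following holds.

Make an oblivious choice of a forest $S$, a $\lambda$-closed set $X$, an embedding of $S[X]$, and a set $F\supset W$ of $|S|-|X|+u$ unused vertices. Suppose that each vertex of $S$ lies in at most $D$ edges outside $S[X]$, and that no vertex of $F$ and no image of a pending vertex is poor. Then almost surely the embedding extends to $S$ using vertices of $F$, so that the $u$ vertices left in $F$ span a cycle.
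\end{lemma}
\begin{proof}
Let $\rho=\lceil\omega^{1/10}\rceil$ and $w_i=\rho^i\lfloor u/2\rfloor$, and let $k\geq0$ be least with $\rho^2w_k\geq n$. Then $\sum_{i\leq k}w_i=o(n)$. For $0\leq i\leq k$ let
\[
q_i=q/2^{i+2},\quad m_i=\lceil w_i/200D\rceil,\quad M_i=\lceil w_i/\rho\rceil,\quad g_i=\lceil q_iw_i/2\rceil.
\]
Note that $q_iw_i\geq(\rho/2)^i\omega^{2/5}D/9$. Take independent copies $H_i,H'_i$ of $\GG(n,q_i)$, for all $i$, inside $\GG(n,q)$. Within a given set of at most $\rho^2w_i$ vertices, either of $H_i,H_i'$ joins all disjoint sets of sizes $m_i$ and $M_i$, except with probability
\begin{equation}\label{joined}
4^{\rho^2w_i}e^{-q_im_iM_i}\leq e^{-w_i}.
\end{equation}

For $i=0,\ldots,k$ in turn, choose $w_i$ new vertices of $V'$ which are not yet poor, and reveal $H_i$ on them. By~\eqref{joined} and Lemma~\ref{prune}, we can delete at most $2m_i$ of them to leave a set $W_i$ in which all sets of size at most $2m_i$ expand by a factor $2D$. Call the deleted vertices poor. For every other vertex outside $W_0\cup\ldots\cup W_i$, reveal its number of neighbours in $W_i$ in $H_i$, and call it poor if this is less than $g_i$. This has probability at most $e^{-q_iw_i/10}$. Almost surely at most $n/D$ vertices are poor in the end. Let $W=\bigcup_iW_i$.

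We extend the embedding in stages $i=k,\ldots,0$. In stage $i$, let $I_i$ be the image of the pending vertices, and let $F_i$ be the unused part of $F\setminus(W_0\cup\ldots\cup W_{i-1})$, which contains $W_i$. We apply Lemma~\ref{extend} to $I_i$ and $F_i$, with parameters $m_i,M_i$ and the edges of $H_i\cup H'_i$. For $i\geq1$ this leaves at most $w_i$ vertices of $F_i$ unused. At the start of stage $i<k$, therefore, at most $2\rho w_i$ vertices of $F$ are unused. There are at most twice as many pending vertices as unembedded ones, so $|I_i\cup F_i|\leq\rho^2w_i$. This holds for $i=k$ too.

The set $I_i\cup F_i$ is determined without further information on $H_i$ or $H'_i$. Condition (b) of Lemma~\ref{extend} thus follows from~\eqref{joined} for $H'_i$. By Lemma~\ref{randexp} with $a=2D$, except with probability $2g_i2^{-g_i}$, every $Y\subset(I_i\cup F_i)\setminus W_i$ with $|Y|\leq2m_i$ has at least $2D|Y|$ neighbours in $W_i$. Subsets of $W_i$ have the same property, so condition (a) holds. The error probabilities sum to $o(1)$.

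In stage $0$ at least $u$ vertices of $F_0$ stay unused, so all of $S$ is embedded. Among the remaining $u$ vertices, sets of size at most $2m_0$ expand by a factor $D-1$, and disjoint sets of sizes $m_0$ and $M_0=o(u)$ are joined. Theorem~\ref{ham} gives the cycle.
\end{proof}

\subsection{Linking systems}
We use two facts about the irreducible characters $\chi$ of the symmetric group $S_w$, for large $w$. M\"uller and Schlage-Puchta~\cite{MSP} proved that, for an absolute constant $0<c_0\leq1$, a permutation $\sigma$ with at most $f$ fixed points, where $1\leq f\leq w$, satisfies
\begin{equation}\label{char}
|\chi(\sigma)|\leq\chi(1)^{1-c_0\log(w/f)/\log w}.
\end{equation}
Also, $\sum_{\chi(1)>1}\chi(1)^{-1}\to0$ as $w\to\infty$ (see~\cite{LS}).

\begin{lemma}\label{network}
Let $L_0$ be a set of $w$ normal stale vertices, each of which has made at most one draw and no scanning probes. Using $G_5$ and draws, we can almost surely find disjoint sets $L_1,\ldots,L_{2\lambda}$, each of $w$ previously fresh vertices, so that every bijection $L_0\to L_{2\lambda}$ is a composition of perfect matchings between consecutive sets.
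\end{lemma}
\begin{proof}
Let $\delta=e^{-\omega^3}$, $g=\lceil\log\log\log n\rceil$ and $w'=\lfloor(1-\delta)w\rfloor$. As $\omega$ grows slowly, $g^{\delta/2}\geq8/\delta^2$. Take a copy of $\GG(n,1/w)$ inside $G_5$.

Given $L_{i-1}$, reveal its edges to the fresh vertices in this graph. The expected number of fresh vertices with exactly $g$ neighbours in $L_{i-1}$ is at least $n/(4\cdot g!)\geq2w$, so with probability $1-e^{-\Omega(w)}$ there are at least $w$. Let $Y$ consist of the first $w$. Their neighbourhoods are independent uniform $g$-sets. With probability at least $1-4^we^{-\delta^2gw/8}$, any subsets of $L_{i-1}$ and $Y$ of size at least $\delta w$ have at least $\delta^2gw/2$ edges between them.

Choosing edges greedily, there are then at least $(\delta^2g/2)^{w'}$ matchings of size $w'$. By the pigeonhole principle, some $w'$-sets $L'\subset L_{i-1}$ and $Y'\subset Y$ have at least
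\begin{equation}\label{many}
4^{-w}(\delta^2g/2)^{w'}\geq g^{w'-\delta w/2}
\end{equation}
perfect matchings between them. Choose such a pair uniformly at random, and make $Y'$ stale. Draw one neighbour from each vertex of $L_{i-1}\setminus L'$, and add these to $Y'$ to form $L_i$. Let $\nu_i$ be the uniform measure on the bijections $L_{i-1}\to L_i$ which consist of the drawn edges and a perfect matching from $L'$ to $Y'$.

Let $\sigma,\sigma'$ be independent samples from $\nu_i$. The vertices of $Y'$ have degree at most $g$. By~\eqref{many}, $\sigma$ and $\sigma'$ agree on $\delta w$ or more vertices of $L'$ with probability at most $2^wg^{-\delta w/2}\leq\delta^w$. Otherwise, $\sigma^{-1}\sigma'$ has at most $3\delta w$ fixed points. Let $a=c_0\log(1/3\delta)/\log w$. If $\chi(1)>1$, then $w-1\leq\chi(1)\leq w^w$, so~\eqref{char} gives
\begin{equation}\label{ratio}
\mathbb E\,\chi(\sigma^{-1}\sigma')/\chi(1)\leq\chi(1)^{-a}+\delta^w\leq2\chi(1)^{-a}\leq\chi(1)^{-a/2}.
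\end{equation}
For the sign character, the left side is the square of the ratio of the determinant to the permanent of the bipartite adjacency matrix of $(L',Y')$. By Hadamard's inequality the determinant is at most $g^{w'/2}$ in absolute value, so this ratio is $o(1)$.

We now use the method of Diaconis and Shahshahani~\cite{DS}. Identify each $L_i$ with $\{1,\ldots,w\}$. Let $\pi$ be a non-trivial irreducible unitary representation with character $\chi$, and let $\hat\nu_i=\sum_\sigma\nu_i(\sigma)\pi(\sigma)$, taken to be $0$ if the step fails. Given the earlier steps, the law of the edges at $L_{i-1}$ and of the pair $(L',Y')$ is invariant under permutations of $L_{i-1}$. The draws do not affect $\sigma^{-1}\sigma'$, so its law is invariant under conjugation. By Schur's lemma, the conditional expectation of $\hat\nu_i^*\hat\nu_i$ is a scalar matrix, whose scalar is bounded in the previous paragraph. As $a\lambda/2\geq3$, in the Hilbert--Schmidt norm we get
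\[
\mathbb E\|\hat\nu_\lambda\cdots\hat\nu_1\|^2\leq\chi(1)^{-2}\quad\text{if }\chi(1)>1,
\]
and the left side is $o(1)$ for the sign character. Let $\nu$ be the law of the composition of independent samples from $\nu_1,\ldots,\nu_\lambda$. By Plancherel's formula,
\[
w!\sum_\sigma\left(\nu(\sigma)-\frac1{w!}\right)^2=\sum_{\chi\neq1}\chi(1)\|\hat\nu_\lambda\cdots\hat\nu_1\|^2,
\]
which has expectation $o(1)$. Almost surely, then, more than half of all bijections $L_0\to L_\lambda$ are compositions of perfect matchings. The same holds from $L_\lambda$ to $L_{2\lambda}$. Two subsets of a finite group, each with more than half of its elements, have the whole group as their product, so the lemma follows. A doubling of this kind is also used in~\cite{CLZ}.
\end{proof}

\section{Proof of Theorem~\ref{main} when $n_1=\Omega(n)$}\label{rest}

Suppose that $n_1\geq\gamma n$, for some fixed $\gamma>0$. Let $\ell$ be the number of vertices with a leaf as a child. Passing to a subsequence, we are in one of the following cases.
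\begin{itemize}
\item Case A: $\ell\log n/n\to\infty$. We will finish the embedding with leaves.
\item Case B: $\ell=O(n/\log n)$. We will finish it with bare paths.
\end{itemize}
Let $\omega\to\infty$ sufficiently slowly, let $\lambda$ and $w$ be as in Section~\ref{structures}, and let $\theta=\omega^{-1/4}$. Let $H$ consist of the $\lceil\omega n/d\rceil$ vertices of $T$ with the most children. Let $D$ be the least integer which is at least $e^{\omega^3}d/\log n$ and exceeds the number of children of every vertex outside $H$. Then $D\leq2d/\omega$.

In Case A there are an integer $c$ and a set $P^*$ of vertices, each with at least $c$ leaf children, such that
\begin{equation}\label{class}
|P^*|\geq\omega n/5d\qquad\text{and}\qquad c|P^*|\geq\omega Dn/5d.
\end{equation}
Indeed, if $D=\lceil e^{\omega^3}d/\log n\rceil$, we can take $c=1$ and all $\ell$ parents of leaves, as $\omega$ grows slowly. Otherwise, each vertex of $H$ has at least $D-1$ children. If half of $H$ have at least $c=\lceil(D-1)/2\rceil$ leaf children, take these vertices. If not, then the tree left by deleting the leaves of $T$ has at least $|H|(D-3)/4$ leaves of its own, and we can again take $c=1$.

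Choose $X_0$ and a colouring as in Section~\ref{capturesec}, with $j_0=0$. In Case A, include $Q=P^*$ among the sets divided by $X_0$. Then \emph{select} each uncoloured component of $T-X_0$ which is not a single leaf independently with probability $\theta$. We may fix these choices so that $o(n)$ vertices are coloured or selected and, in Case A, at least $\theta|P^*|/2$ vertices of $P^*$ are selected or lie in $X_0$. Embed $X_0$ by draws. Below, some vertices of the random graph are \emph{reserved}. They are stale, and are used only as described.

\medskip\noindent\textbf{Step 1: absorbers.}
In Case A, let $s=\lceil\theta^2|P^*|\rceil$. Choose $s$ vertices of $P^*$ which are selected or lie in $X_0$, and set aside $c$ leaf children of each. Embed the selected components by draws, except for these leaves. Apply Lemma~\ref{absorb} in $G_2$, where $P^0$ is the image of the $s$ vertices and $R^0$ is fresh, to get $P$, $R$ and $u$. Here $qs=\Omega(\sqrt\omega)$ and $cs\leq2\theta^2n$. Reserve $R$, and make stale all vertices which are not absorbable. Embed by draws the leaves set aside at $P^0\setminus P$, and let $S$ be $T$ without the leaves set aside at $P$.

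In Case B, apply Lemma~\ref{absorb} twice, in $G_2$ and $G_3$, with $c=1$, $s=w$ and four disjoint fresh sets, to get $(P_1,R_1)$ and $(P_2,R_2)$. Call a vertex absorbable if it is so for both, and make all other vertices stale. Let $u'=\lfloor w/3\rfloor$. Add fresh vertices to $R_i$ until $|P_i|-|R_i|=u'$. Then, until $|P_i|=w$, add a fresh vertex to $P_i$ and a neighbour drawn from it to $R_i$. Reserve these four sets. For an oblivious choice of $u'$ further absorbable vertices $U_i$, there is almost surely a perfect matching from $P_i$ to $R_i\cup U_i$. Let $t=\lceil\log n/\omega^{3/2}\rceil$ and $u=u't$.

\medskip\noindent\textbf{Step 2: reservoirs.}
In both cases $n/\log n\leq u=o(n)$ and $qu=\Omega(\sqrt\omega D)$, using~\eqref{class} in Case A and $D\leq2d/\omega$ in Case B. Apply Lemma~\ref{reservoir} in $G_4$, with $V'$ the set of fresh vertices. Make $W$ and the poor vertices stale.

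In Case B, now draw a neighbour $v^+$ from each $v\in P_1\cup R_1\cup R_2$, giving sets $P_1^+$, $R_1^+$ and $R_2^+$. Apply Lemma~\ref{network} with $L_0=P_2$. Reserve all these vertices, of which there are $O(\lambda w)=o(n)$.

\medskip\noindent\textbf{Step 3: covering the bad vertices.}
Let $B$ be the set of vertices which are neither used nor reserved, and which are poor or not absorbable. Then $B\cap W=\emptyset$ and $|B|=O(\theta^2n)$, so $|B|\leq\theta n_1/256=m_0/8$. Use Lemma~\ref{capture} to embed the coloured components so that they cover $B$. The embedded set is now $\lambda_0$-closed in $T$.

\medskip\noindent\textbf{Step 4: vertices of large degree.}
In Case B, we first choose the bare paths. The tree left by deleting the leaves of $T$ has at most $\ell$ leaves, and so at most $\ell$ vertices with two or more children. Thus at least $\gamma n-o(n)$ vertices have degree $2$ in $T$ and lie on $O(n/\log n)$ paths of such vertices. Delete from these paths the vertices of $H\cup X_0$ and their children, the vertices of links, and the coloured vertices. At least $\gamma n/2$ vertices remain, on $O(\omega n/\log n)$ paths. Let $k=t+2\lambda+2=O(\log n/\omega^{3/2})$. We can therefore find among them $w$ disjoint paths of length $k+2\lambda+4$. Let $Q_1,\ldots,Q_w$ be their middle subpaths of length $k$.

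In both cases, let $Z$ consist of $H$, the vertices of all links, and the ends of any paths $Q_i$. By Lemma~\ref{closure}, the embedded set together with $Z$ lies in a $(\lambda+1)$-closed set $X'$ which has $O(\lambda|Z|)=o(n)$ new vertices, none of them leaves. In Case B, the last part of that lemma shows that $X'$ contains no interior vertex of a path $Q_i$, and no neighbour of one of its ends. Place one end of each $Q_i$ in $P_1^+$ and the other in $L_{2\lambda}$. In both cases, embed the rest of $X'$ by draws.

Scan the vertices of $H\cup X_0$ which have unembedded children. They are not coloured, so Lemma~\ref{scan} applies to them. In total they have at most $n-n_1+|H\cup X_0|\leq(1-\gamma/2)n$ children. By Lemma~\ref{scan} and Hall's theorem, we can embed their remaining children on fresh vertices, leaving out any leaves which are still set aside. We make no further probes.

\medskip\noindent\textbf{Step 5: the rest of the forest.}
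In Case B, form $S$ from $T$ by deleting the interiors of the paths $Q_i$ and adding $w-u'$ new disjoint paths of length $t-3$. Place one end of each new path in $R_1^+$ and the other in $R_2^+$.

In both cases, the embedded set $X$ is $\lambda$-closed in $S$, and each vertex lies in at most $D$ edges outside $S[X]$. No vertex of $X_0$, and no coloured or selected vertex, is pending. Every pending vertex was therefore placed on a vertex which was still fresh after the poor vertices were made stale. Let $F$ be the set of vertices neither used nor reserved. Then $W\subset F$, and by Step 3 every vertex of $F$ is absorbable and not poor. The difference $|F|-(|S|-|X|)$ is $c|P|-|R|=u$ in Case A, and
\[
w(k-1)-w(2\lambda+1)-(w-u')t=u
\]
in Case B. By Lemma~\ref{reservoir}, we can almost surely embed the rest of $S$, leaving a set $U$ of $u$ absorbable vertices which spans a cycle.

\medskip\noindent\textbf{Step 6: absorbing.}
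Nothing about $G_2$ or $G_3$ has been revealed since Step 1. In Case A, there is thus almost surely a perfect $c$-matching from $P$ to $R\cup U$. This supplies the missing leaves.

In Case B, cut the cycle on $U$ into $u'$ paths with $t$ vertices each. Let $U_1$ and $U_2$ be the sets of their first and last vertices. The new paths of $S$, extended by the edges $vv^+$, give $w-u'$ further paths with $t$ vertices, running from $R_1$ to $R_2$. Almost surely there are perfect matchings from $P_i$ to $R_i\cup U_i$, for $i=1,2$. Adding these, and the edges between $P_1^+$ and $P_1$, gives $w$ disjoint paths of length $t+2$ from $P_1^+$ to $P_2=L_0$. By Lemma~\ref{network}, we can continue them disjointly through $L_1,\ldots,L_{2\lambda}$ so that, for each $i$, the path starting at the image of one end of $Q_i$ finishes at the image of the other. These paths have length $k$, and complete the copy of $T$. Together with Section~\ref{leafy}, this proves Theorem~\ref{main}(i).\qed

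\end{document}
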